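\documentclass[11pt]{article}
\usepackage[a4paper, total={5.8in, 8in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ReO}{\operatorname{Re}\Omega}
\newcommand{\ImO}{\operatorname{Im}\Omega}
\newcommand{\Int}{\operatorname{int}}

\title{A counterexample to the Donaldson-Scaduto conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Donaldson and Scaduto conjectured that three irreducible $(-2)$-classes with sum zero on a hyperk\"ahler K3 surface $X$ determine a unique associative submanifold of $X\times\R^3$ with three cylindrical ends, expected to be a three-holed $3$-sphere. We disprove this conjecture. On an open subset of a real hypersurface of hyperk\"ahler structures, there is a one-parameter family of associatives with the prescribed ends, and there is no three-holed $3$-sphere. We also prove the conjecture for a non-empty open set of K3 surfaces. Both results rest on a classification of special Lagrangian currents with prescribed ends in the product of a Gibbons-Hawking space with $\R^2$, by a real Monge-Amp\`ere equation with point masses.
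\end{abstract}

\section{Introduction}

In Donaldson's program \cite{D}, a $G_2$-manifold with a coassociative K3 fibration is described, as the fibers shrink, by data on the 3-dimensional base. Donaldson and Scaduto \cite{DS} proposed that associative submanifolds should then correspond to certain graphs in the base. This requires a local model at each trivalent vertex, which they described as follows.

Let $(X,\omega_1,\omega_2,\omega_3)$ be a hyperk\"ahler K3 surface. The \emph{period vector} of $\alpha\in H_2(X;\mathbb Z)$ is $v(\alpha)=(\int_\alpha\omega_r)_{r=1}^3\in\R^3$. A $(-2)$-class $\alpha$ is \emph{irreducible} if it is not a sum of several $(-2)$-classes whose period vectors are positive multiples of $v(\alpha)$. It is then represented by a unique sphere $\Sigma$ which is holomorphic for the complex structure determined by $v(\alpha)$, and $\Sigma\times\R^+v(\alpha)$ is associative in $X\times\R^3$.

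\begin{conjecture}[Donaldson-Scaduto]\label{conj}
Let $\alpha_1,\alpha_2,\alpha_3$ be irreducible $(-2)$-classes with sum zero, and let $P_i=\Sigma_i\times\R^+v(\alpha_i)$.
\begin{itemize}
\item[(E)] Some associative three-holed $3$-sphere in $X\times\R^3$ has ends $P_1,P_2,P_3$.
\item[(U)] At most one associative submanifold of $X\times\R^3$ has ends $P_1,P_2,P_3$.
\end{itemize}
\end{conjecture}

Submanifolds are always smooth and embedded. The original statement \cite[Conjecture 1]{DS} asserts existence, and uniqueness up to translation, without naming the topology. It implies (U), since no non-zero translation preserves all three asymptotic cylinders. The form (E) is \cite[Conjecture 1]{EL}.

Earlier results concern the local version, in which $X$ is an $A_2$-type ALE space. There Habibi Esfahani and Li \cite{EL} proved (E). Bera, Habibi Esfahani and Li \cite{BEL} proved uniqueness among three-holed $3$-spheres, and left open whether other topologies occur. Both papers also treat Gibbons-Hawking spaces whose monopole points are exactly the vertices of a convex polygon. To our knowledge, the conjecture had not been decided for any K3 surface. We show that it is false.

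\begin{theorem}[Counterexample]\label{thm:counter}
There is a hyperk\"ahler K3 surface, with irreducible $(-2)$-classes $\alpha_1,\alpha_2,\alpha_3$ of sum zero, for which both \emph{(E)} and \emph{(U)} fail. The ends $P_1,P_2,P_3$ are shared by a one-parameter family of associatives homeomorphic to a three-holed $S^1\times S^2$, and every associative submanifold with these ends has $b_1>0$. This holds on a non-empty open subset of a real hypersurface in the space of hyperk\"ahler structures.
\end{theorem}

The failure is already visible locally, once we allow additional monopole points. Let $u:X\to\R^3$ be an ALE or ALF Gibbons-Hawking space with monopole points $p_1,\dots,p_N$. Suppose $p_1,\dots,p_n$ are the vertices, in counterclockwise order, of an open convex polygon $U\subset\{u_3=0\}$, and put $\Sigma_i=u^{-1}[p_i,p_{i+1}]$, with $i$ taken modulo $n$. The other monopole points may lie anywhere in $\R^3\setminus\partial U$. Throughout,
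\[
k=\text{the number of monopole points in }U.
\]
Given $c_i\in\R$, let $\ell_i$ be a ray in the line $\{y\in\R^2 \mid (p_{i+1}-p_i)\cdot y=c_i\}$, pointing along the outer unit normal $\nu_i$ of the edge $[p_i,p_{i+1}]$. The half-cylinders $L_i=\Sigma_i\times\ell_i$ are special Lagrangian in $X\times\R^2$.

\begin{theorem}[Local classification]\label{thm:local}
Special Lagrangian cycles in $X\times\R^2$ with ends $L_1,\dots,L_n$ exist if and only if $\sum c_i=0$. In that case they are in bijection with the vectors $m\in[0,\infty)^k$. The cycle $L(m)$ is smooth if and only if every entry of $m$ is positive, and it is then an $n$-holed connected sum of $k$ copies of $S^1\times S^2$. In particular, for $k=0$ there is exactly one cycle, and it is a smooth $n$-holed $3$-sphere.
\end{theorem}

Here a cycle is a closed integral current, so neither regularity nor topology is assumed. The case $N=n$ recovers the existence theorem of \cite{EL}, and removes the topological hypothesis of \cite{BEL}.

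Now let $X$ be ALE, let $n=3$, and put $\alpha_i=[\Sigma_i]$. A hyperk\"ahler K3 surface $X'$ is \emph{$\epsilon$-close} to $X$ if it is equipped with an embedding of $\{|u|\le1/\epsilon\}\subset X$, along which its triple differs from that of $X$ by less than $\epsilon$ in $C^{\lfloor1/\epsilon\rfloor}$. Let $\alpha_{ab}\in H_2(X;\mathbb Z)$ be the class of the sphere above an arc from $p_a$ to $p_b$. We call $X'$ \emph{aligned} if the period vectors in $X'$ of the classes $\alpha_{ab}$, for $p_a,p_b\in\{u_3=0\}$, span a plane, as they do in $X$.

\begin{theorem}[K3 surfaces near an ALE space]\label{thm:K3}
There is $\epsilon>0$, depending on $X$, such that on every K3 surface $X'$ which is $\epsilon$-close to $X$, the classes $\alpha_i$ are irreducible and the following hold.
\begin{enumerate}
\item If $k=0$, then \emph{(E)} and \emph{(U)} are true.
\item If $k\ge1$ and $X'$ is aligned, there is a $k$-parameter family of associatives with ends $P_i$, each a three-holed connected sum of $k$ copies of $S^1\times S^2$.
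\item If $k\ge1$, $X'$ is aligned, and all monopole points lie in $\{u_3=0\}$, then every associative submanifold with ends $P_i$ has $b_1>0$.
\end{enumerate}
\end{theorem}

For $N\le16$, Foscolo's construction \cite{Fo} gives aligned K3 surfaces arbitrarily close to $X$ (Proposition \ref{prop:foscolo}). In that range, the conjecture therefore holds on all K3 surfaces near $X$ if and only if $k=0$. Theorem \ref{thm:counter} is the case $N=4$, $p_4\in U$, where alignment is the single equation $\det(v(\alpha_{12}),v(\alpha_{13}),v(\alpha_{14}))=0$.

\begin{remark}
The counterexamples have codimension one. They are not generic, but they cannot be avoided in generic one-parameter families. We do not decide whether Conjecture \ref{conj} holds for a generic K3 surface, nor whether an associative of some topology exists on every K3 surface.
\end{remark}

\textbf{Plan of the paper.} Section \ref{sec:prelim} fixes conventions. In Section \ref{sec:reduction}, positivity of intersections shows that every cycle with ends $L_i$ comes from a solution of a real Monge-Amp\`ere equation, with a free point mass at each monopole point in $U$. Section \ref{sec:regularity} proves the converse and completes Theorem \ref{thm:local}. Section \ref{sec:K3} proves Theorem \ref{thm:K3}. Its main tool is a convex function on $\R^2$ attached to any cycle, with no symmetry assumed. Part 3 also uses Floer theory.

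\section{Preliminaries: ambient spaces and cycles}\label{sec:prelim}

\noindent\textbf{Gibbons-Hawking spaces.} The map $u:X\to\R^3$ is the quotient by a $U(1)$-action with generator $\xi$, which is free except for one fixed point above each $p_a$. With cyclic indices, the triple is
\[
\omega_r=\theta\wedge du_r+V\,du_{r+1}\wedge du_{r+2},\qquad V=A+\sum_{a=1}^N\frac1{2|u-p_a|},
\]
where $\theta$ is a connection form with $d\theta=-*dV$. The space is ALE if $A=0$ and ALF if $A>0$. The classes $\alpha_{ab}$ span $H_2(X)$, and $v(\alpha_{ab})=2\pi(p_b-p_a)$. For the complex structure determined by a unit vector $w$, the component of $u$ orthogonal to $w$ is holomorphic. Hence the irreducible compact curves are spheres above segments parallel to $w$ that join two monopole points.

\medskip\noindent\textbf{Calabi-Yau and $G_2$ structures.} For any hyperk\"ahler 4-manifold $X$, we follow \cite{EL} and equip $X\times\R^2$ with
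\[
\omega=\omega_3+dy_2\wedge dy_1,\qquad \Omega=(\omega_1+i\omega_2)\wedge(dy_2+i\,dy_1),
\]
and $X\times\R^3$ with $\phi=dy_1\wedge dy_2\wedge dy_3-\sum\omega_r\wedge dy_r$. Rotate the triple so that the $v(\alpha_i)$ lie in $\R^2\times\{0\}$. An associative with ends $P_i$ lies in $\{y_3=0\}$, by the maximum principle for the harmonic function $y_3$ \cite[Lemma 1]{BEL}. The rotation $(y_1,y_2)\mapsto(y_2,-y_1)$ carries $\phi|_{y_3=0}$ to $\ReO$. Conjecture \ref{conj} is thus a statement about special Lagrangians in $X\times\R^2$. In the Gibbons-Hawking case, $P_i$ corresponds to $L_i$ with $c_i=0$.

\medskip\noindent\textbf{Special Lagrangian cycles.} A \emph{cycle} is a locally integral 3-current $T$ with $\partial T=0$, calibrated by $\ReO$. We write $\|T\|$ for its mass measure. It \emph{has ends} $L_i$ if, outside a compact set, it is a multiplicity one union of normal graphs over the $L_i$, which tend to zero in $C^1$ at infinity. The ends of associatives are understood in the same way. Since $\ReO$ is exact, there are no non-zero compact cycles.

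We use the following standard facts \cite{Si}. Cycles are stationary and satisfy the monotonicity formula. A sequence of cycles with locally bounded mass, in smoothly converging ambient structures, has a subsequence converging to a cycle, both as currents and as varifolds. The supports converge as well. By Allard's theorem, the convergence is smooth wherever the limit is smooth with multiplicity one. Likewise, a point with a multiplicity one tangent plane is smooth.

The following lemma is proved in the Appendix.

\begin{lemma}[Exponential decay]\label{lem:decay}
Let $t$ be the coordinate on $[0,\infty)$.
\begin{enumerate}
\item[(a)] Let $h$ be a function and $\tau$ a closed 2-form on $S^2\times[0,\infty)$. Suppose $|\tau|\le\Lambda|dh|$, $dh\wedge\tau\ge\Lambda^{-1}|dh|^2\,\mathrm{vol}$, and $dh\to0$ at infinity. Then $\int_{t\ge s}|dh|^2\le Ce^{-2\gamma s}\sup|dh|^2$, where $C,\gamma>0$ depend only on $\Lambda$.
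\item[(b)] Suppose a special Lagrangian is the graph of a normal field over a half-cylinder $L_i$, which is sufficiently small in $C^1$ and tends to zero in $C^1$. Then for $t\ge1$ the field and all its derivatives are $O(e^{-\gamma t})$. The constants are uniform under small changes of the hyperk\"ahler structure.
\end{enumerate}
\end{lemma}

\section{Dimensional reduction and Monge-Amp\`ere equation with point masses}\label{sec:reduction}

In this section and the next, $X$ is a Gibbons-Hawking space as in Theorem \ref{thm:local}.

\subsection{The reduced curve}

We first extend an observation of \cite{BEL} to currents.

\begin{lemma}\label{lem:invariant}
Let $T$ be a cycle such that $u$ is bounded on its support, and $\|T\|(\{|y|\le R\})=O(R)$. Then $du_3$ vanishes on almost every tangent plane, and $T$ is $U(1)$-invariant. If $T$ has ends $L_i$, it is supported in $\{u_3=0\}$.
\end{lemma}

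\begin{proof}
The function $u_3$ is harmonic. Its Hessian is Hermitian, since $u_3$ is the moment map of a Killing field. So the Hessian has zero trace on Lagrangian planes. Let $\chi(y)$ be a cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$. The first variation along $\chi^2u_3\nabla u_3$ gives
\[
\int\chi^2|\nabla^Tu_3|^2\,d\|T\|\le4\int u_3^2|\nabla\chi|^2\,d\|T\|\le C/R.
\]
Thus $\nabla^Tu_3=0$. The tangent planes are Lagrangian, so they contain $\xi$. Since $\partial T=0$, Cartan's formula gives invariance.

Suppose $T$ has ends $L_i$, and let $f\ge0$ be smooth and zero near $0$. The current $f(u_3)T$ is closed and compactly supported. Pairing it with the exact form $\ReO$ gives $\int f(u_3)\,d\|T\|=0$.
\end{proof}

Let $\cP$ be the set of monopole points in $\{u_3=0\}=\R^2$, and put $Z_{\rm red}=(\R^2\setminus\cP)\times\R^2$. The fixed locus in $X\times\R^2$ is 2-dimensional, so it carries no mass. An invariant cycle in $\{u_3=0\}$ is therefore determined by its quotient $S$, a closed integral 2-current in $Z_{\rm red}$. On every level set of $u_3$, we have $\omega=\eta_1$, $\ImO=\theta\wedge\eta_2$ and $\ReO=\theta\wedge\sigma$, where
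\begin{gather*}
\eta_1=V\,du_1\wedge du_2-dy_1\wedge dy_2,\qquad \eta_2=du_1\wedge dy_1+du_2\wedge dy_2,\\
\sigma=du_1\wedge dy_2-du_2\wedge dy_1.
\end{gather*}
For a unit vector $e\in\R^2$, write $e^\perp=(-e_2,e_1)$, and define
\[
\pi_e(u,y)=(e\cdot u,\ e^\perp\cdot y),\qquad \sigma_e=d(e\cdot u)\wedge d(e^\perp\cdot y).
\]
Let $J$ be the almost complex structure for which all the forms $\zeta_e=\sqrt V\,e\cdot du+i\,e^\perp\cdot dy$ have type $(1,0)$. Then
\[
\zeta_e\wedge\zeta_{e^\perp}=\eta_1-i\sqrt V\eta_2,\qquad \tfrac i2\zeta_e\wedge\bar\zeta_e=\sqrt V\sigma_e,\qquad \sigma=\sigma_e+\sigma_{e^\perp}.
\]
So $\sigma$ is a symplectic form compatible with $J$, and the tangent planes of $S$ are positively oriented complex lines. On such lines $\sigma_e\ge0$. Moreover, \emph{the fibers of every $\pi_e$ are $J$-holomorphic}.

\begin{proposition}[Rivi\`ere-Tian \cite{RT}; positivity of intersections \cite{MS}]\label{prop:positivity}
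In a symplectic 4-manifold with a compatible almost complex structure $J$, a closed integral 2-current calibrated by the symplectic form is a locally finite sum of $J$-holomorphic curves with positive multiplicities. Two such currents with no common component meet in isolated points. The local intersection numbers are positive, and equal $1$ only where both currents are smooth, have multiplicity one, and are transverse.
\end{proposition}

\subsection{Graphicality}

If $\sum c_i=0$, choose $b_i$ with $b_{i+1}-b_i=c_i$. For $m\in[0,\infty)^k$, consider the following problem for a convex function $\varphi\in C(\overline U)$, in the sense of Alexandrov:
\begin{equation}\label{MA}
\det D^2\varphi=V+\sum_{p_a\in U}m_a\delta_{p_a},\qquad \varphi(p_i)=b_i,\qquad \varphi\text{ is affine on each edge}.
\end{equation}
Without point masses, this is the equation of \cite{EL}.

\begin{proposition}\label{prop:graph}
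Let $T$ be a cycle with ends $L_i$. Then $\sum c_i=0$, and $S$ is the multiplicity one graph of $\nabla\varphi$ over $U\setminus\cP$, where $\varphi$ solves \eqref{MA} for some $m$.
\end{proposition}

\begin{proof}
\textbf{Step 1 (Degree of $\pi_e$).} Suppose $e\ne\pm\nu_i$ for all $i$. Then $e^\perp\cdot y$ is proper on the support of $T$. So $\pi_e|_S$ has a degree over each strip $I\times\R$, where $I$ is a component of $\R\setminus(e\cdot\cP)$. We compute it by letting $e^\perp\cdot y\to+\infty$. Only the ends with $e^\perp\cdot\nu_i>0$ contribute, and each contributes $1$ over the interval $e\cdot[p_i,p_{i+1}]$. These intervals tile $e\cdot\overline U$. Hence the degree is $1$ if $I\subset e\cdot U$, and $0$ otherwise.

\textbf{Step 2 (Arbitrary fibers).} Let $e$ be any unit vector. A component of $S$ lying in a fiber of $\pi_e$ would contain a full line $\{u\}\times(y_0+\R e)$. This line would run out along two ends with opposite directions, so $u$ would lie on two disjoint edges. Thus there is no such component.

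Local intersection numbers persist when a fiber is perturbed to one of those in Step 1. By Proposition \ref{prop:positivity}, $S$ therefore meets each fiber of each $\pi_e$ at most once, transversally, at a smooth point of multiplicity one. For the same reason, $S$ misses the fibers with $e\cdot u\notin e\cdot U$. Hence $S$ is a smooth surface, and $u(S)\subset U$.

\textbf{Step 3 (The potential).} Two points with the same $u$ lie in a common fiber of some $\pi_e$. A vector with $du=0$ is tangent to such a fiber. So $u:S\to U\setminus\cP$ is an injective local diffeomorphism. It is proper, since $u$ approaches $\partial U$ along the ends, and therefore it is onto. The equations $\eta_1|_S=\eta_2|_S=0$ say that the derivative of the resulting map $y(u)$ is symmetric with determinant $V$. In particular, it is definite.

Near points of $\cP\cap U$ the map $y(u)$ is bounded, so the closed form $y\cdot du$ has no periods. Hence $y=\nabla\varphi$, where $\varphi$ is locally Lipschitz on $U$. By restricting to segments that miss $\cP$, we see that $\varphi$ is convex or concave on all of $U$. For fixed $(u_0,y_0)\in S$, the quantity $(u-u_0)\cdot(y-y_0)$ tends to $+\infty$ along the ends. So $\varphi$ is convex. Its Monge-Amp\`ere measure is $V$ plus finite atoms at $\cP\cap U$.

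\textbf{Step 4 (Boundary values).} Lemma \ref{lem:decay}(b) gives $|\nabla\varphi|\le C(1+|\log\operatorname{dist}(u,\partial U)|)$, so $\varphi$ extends continuously to $\overline U$. When $u$ approaches a compact part of the $i$-th open edge, the point $(u,\nabla\varphi)$ leaves every compact set, because $u(S)\subset U$. It must do so along the $i$-th end, so $(p_{i+1}-p_i)\cdot\nabla\varphi\to c_i$. Thus $\varphi$ is affine on the edge, with $\varphi(p_{i+1})-\varphi(p_i)=c_i$.
\end{proof}

\subsection{The Dirichlet problem}

On a bounded convex domain, the Dirichlet problem has a unique continuous convex solution whenever the measure is finite and the boundary data has a continuous convex extension \cite{Ha}. In our case, the lower convex envelope of the values $b_i$ is such an extension. So \eqref{MA} has a unique solution $\varphi$ for each $m$. Since the dimension is two and $V\ge c>0$ on $U$, the function $\varphi$ is strictly convex in $U$, and smooth in $U\setminus\cP$ \cite{Fi}.

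The next lemma corresponds to \cite[Proposition 1]{EL}.

\begin{lemma}
The function $\varphi$ has no subgradient at any point of an open edge.
\end{lemma}

\begin{proof}
We may assume that the edge lies in $\{u_1=0\}$, that $\varphi=0$ on it, and that $U\subset\{u_1>0\}$. At every point of the open edge, the subgradients are the vectors $(\lambda,0)$ with $\varphi\ge\lambda u_1$. If there are any, take the largest $\lambda$ and subtract $\lambda u_1$. Then $\varphi/u_1$ decreases to $0$ as $u_1\to0$, locally uniformly along the open edge. Let $I$ be a compact interval in the open edge. On $(0,\epsilon)\times I$, convexity gives $\partial_1\varphi=o(1)$ and $\partial_2\varphi=o(\epsilon)$. The gradient image of this rectangle has area $o(\epsilon)$, contradicting $V\ge c$.
\end{proof}

It follows that for each $y\in\R^2$, the function $\varphi(u)-y\cdot u$ has a unique minimum point $u(y)\in\overline U$. This point depends continuously on $y$, and never lies on an open edge. For $p_a\in\overline U$, let $C_a$ be the set of subgradients at $p_a$. These are disjoint closed convex sets, and the complement of their union is $\nabla\varphi(U\setminus\cP)$. For $p_a\in U$, the set $C_a$ is non-empty and compact, with area $m_a$.

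From now on, $S$ denotes the graph of $\nabla\varphi$ over $U\setminus\cP$. It is closed in $Z_{\rm red}$, and its closure in $\R^4$ is the graph of $u(y)$ over
\[
D=\R^2\setminus\bigcup_a\Int C_a.
\]

The following estimate is obtained in \cite{EL}, also from the finiteness of the gradient image's area.

\begin{lemma}\label{lem:thin}
For $i\le n$, the set $C_i$ has non-empty interior. If $y\in D$ and $|y|$ is large, then $y$ is within $C/|y|$ of some ray $\ell_i$. As $y\to\infty$ near $\ell_i$, the point $u(y)$ approaches $[p_i,p_{i+1}]$.
\end{lemma}

\begin{proof}
The polygons $W_i=\{y\mid b_i-p_i\cdot y\le b_l-p_l\cdot y\text{ for all }l\le n\}$ tile the plane, and $C_i\subset W_i$. Every point of $\Int W_i\setminus C_i$ is a subgradient at a point of $U$. So $W_i\setminus C_i$ has finite area. Outside a compact set, $W_i$ agrees with a wedge bounded by the lines of $\ell_{i-1}$ and $\ell_i$. This proves the first claim.

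Let $q$ be the apex of the wedge. Take a large $y\in D\cap W_i$, and put $d=\min(1,\operatorname{dist}(y,\partial W_i))$. The convex hull of the two discs of radius $d/2$ centered at $y\pm\frac12(y-q)$ lies in $W_i$. It is symmetric about $y$, so a line through $y$ separates half of it from $\Int C_i$. Hence $d\,|y-q|\le C$.

Finally, $y\cdot(p_i-u(y))\le2\max|\varphi|$. Dividing by $|y|$ gives the last claim.
\end{proof}

\section{Regularity, asymptotics, and topology of the local models}\label{sec:regularity}

Let $L(m)$ be the current of integration over the circle bundle above $S$. By strict convexity, every $\pi_e$ is injective on $S$. Therefore
\begin{equation}\label{degreeone}
\int_{S\cap\pi_e^{-1}(E)}\sigma_e\le\operatorname{Area}(E)\qquad\text{for every open set }E\subset\R^2.
\end{equation}
This inequality passes to limits of translations and rescalings. Since $\sigma=\sigma_e+\sigma_{e^\perp}$, it also gives
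\begin{equation}\label{massbound}
\|L(m)\|\big(\{|u-u_0|\le\rho,\ |y-y_0|\le R\}\big)\le C\rho R.
\end{equation}
As in \cite{EL}, it follows that $\partial L(m)=0$. Indeed, within distance $r$ of a fixed point we have $|u-p_a|\le Cr^2$. Cutting off a test form at this scale therefore produces an error $O(r^{-1}r^2)$ in Stokes' formula. So $L(m)$ is a cycle, and it is smooth away from the fixed locus.

\subsection{Smoothness}

\begin{proposition}\label{prop:smooth}
Let $p_a\in\overline U$. The cycle $L(m)$ is smooth above $p_a$ if and only if $C_a$ has non-empty interior.
\end{proposition}

\begin{proof}
The fixed points of $L(m)$ above $p_a$ form a copy of $\partial C_a$. If $C_a$ has empty interior, then $p_a\in U$, and this set is a point or a compact segment. But the fixed set of a non-trivial smooth circle action on a 3-manifold is a 1-manifold without boundary. So $L(m)$ is singular.

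Now suppose $C_a$ contains a disc $B_\rho(y')$. Translate so that $p_a=0$ and the point in question has $y=0$. Let $T_0$ be a tangent cone there. It is an invariant cycle for the flat space with $V=1/(2|u|)$. Its reduced curve $S_0$ is invariant under $(u,y)\mapsto(\lambda^2u,\lambda y)$.

\textbf{Step 1 (A wedge).} Monotonicity of subgradients gives $u\cdot(y-z)\ge0$ on $S$, for all $z\in B_\rho(y')$. In the limit,
\begin{equation}\label{wedge}
-u\cdot y'\ge\rho|u|\qquad\text{on }S_0.
\end{equation}
So $u(S_0)$ lies in a wedge of angle less than $\pi$.

\textbf{Step 2 (A conserved quantity).} Contracting $\eta_1$ and $\eta_2$ with the tangent field $2u\cdot\partial_u+y\cdot\partial_y$ gives
\[
|u|^{-1}\,u\times du=y\times dy,\qquad y\cdot du=2u\cdot dy\qquad\text{on }S_0,
\]
where $u\times y=u_1y_2-u_2y_1$. Put $r^2=2|u|+|y|^2$. The second identity gives $r^2d(u\cdot y)=3|u|\,y\cdot du+3|y|^2u\cdot dy$. Hence
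\[
r^2d(u\cdot y)-\tfrac32(u\cdot y)\,d(r^2)=3(u\times y)\big(|u|^{-1}u\times du-y\times dy\big)=0.
\]
So $H=(u\cdot y)/r^3$ is constant on each irreducible component $S'$ of $S_0$. This is the first integral in the classification of invariant cones by Joyce and Haskins, see \cite{J}.

\textbf{Step 3 (The components are flat).} We claim that $\arg u$ attains its maximum on $S'$. If $H\ne0$, then $|u|\ge|H||y|^2$, so $S'$ is compact modulo scaling. If $H=0$, then $y\cdot u=0$ and $y\cdot du=0$. Since $y$ does not vanish on any open subset of $S'$, the function $\arg u$ is constant.

At a maximum point, choose $e\perp u$ with $e\cdot u\le0$ on $S'$. An isolated intersection of $S'$ with the fiber of $\pi_e$ through this point would persist to fibers with $e\cdot u>0$. So $S'$ lies in the fiber. By scaling invariance it is a half-plane $\R^+w\times\R w^\perp$, which is the reduction of a 3-plane.

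\textbf{Step 4 (Multiplicity).} Take $e=-y'/|y'|$. By \eqref{wedge}, $e\cdot w>0$ for every component, so $\pi_e$ maps each one onto $\R^+\times\R$. By \eqref{degreeone}, there is only one component, and it has multiplicity one. Allard's theorem now applies.
\end{proof}

\subsection{Asymptotics and topology}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Translate $L(m)$ by $-z$, where $z\to\infty$ along $\ell_i$. By \eqref{massbound} and Lemma \ref{lem:thin}, subsequences converge to cycles supported in $\Sigma_i\times\R\nu_i$. By the constancy theorem, each limit is an integer multiple of this cylinder. The multiplicity is at most one by \eqref{degreeone}. It is not zero, since distant points of $\ell_i$ belong to $D$. So the convergence is smooth, and by Lemma \ref{lem:thin}, $L(m)$ has ends $L_i$.

By Proposition \ref{prop:graph} and uniqueness for \eqref{MA}, the $L(m)$ are all the cycles with these ends. They are distinct, since $S$ determines $m$. The smoothness criterion follows from Lemma \ref{lem:thin} and Proposition \ref{prop:smooth}.

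When $L(m)$ is smooth, cap each end equivariantly with a 3-ball. We obtain a closed oriented 3-manifold with a circle action that is free away from its fixed set. The orbit space is $D$ with its ends capped, which is a compact planar surface with $k+1$ boundary circles. Such a manifold is the connected sum of $k$ copies of $S^1\times S^2$ \cite{R}.
\end{proof}

\begin{remark}
For $V=1/(2|u|)$, the radial solution with mass $m$ at the origin has $|\nabla\varphi|^2=|u|+m/\pi$. It gives the Harvey-Lawson $T^2$-cone \cite{HL} when $m=0$, and one of its smoothings when $m>0$.
\end{remark}

\section{K3 surfaces near an ALE space}\label{sec:K3}

\subsection{The setup}

From now on, $X$ is ALE, $n=3$, and $c_i=0$.

\begin{proposition}[Foscolo \cite{Fo}]\label{prop:foscolo}
If $N\le16$, then for every $\epsilon>0$ there is an aligned K3 surface which is $\epsilon$-close to $X$.
\end{proposition}

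\begin{proof}
The ALF spaces with the same monopole points converge to $X$ as $A\to0$, so it suffices to approximate one of them. By \cite[Theorem 1.1]{Fo}, eight dihedral and at most sixteen cyclic ALF spaces, of total Euler characteristic $24$, occur together as the rescaled limits of a sequence of hyperk\"ahler K3 surfaces. We take our space, $16-N$ Taub-NUT spaces, and eight Atiyah-Hitchin manifolds.

The construction starts from a closed triple which, after rescaling, equals the ALF triple on regions exhausting the ALF space. This triple is then corrected by exact forms and by small constant linear combinations of its own three members \cite[Section 2.1]{Fo}. So the period vectors of all the $\alpha_{ab}$ change by one linear map close to the identity. This gives alignment.
\end{proof}

It suffices to prove the statements of Theorem \ref{thm:K3} for large $j$, along any sequence of K3 surfaces $X_j$ which are $\epsilon_j$-close to $X$, with $\epsilon_j\to0$. After rotations tending to the identity, we may assume $\int_{\alpha_i}\omega_3^j=0$. Alignment then means that $\int_{\alpha_{ab}}\omega_3^j=0$ for all $p_a,p_b\in\cP$.

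The spheres $\Sigma_i$ are special Lagrangian in $X$ with $b_1=0$. So they deform to spheres $\Sigma_i^j\to\Sigma_i$, which are holomorphic for the complex structures determined by their period vectors $v_i^j$ \cite{M}. A smooth $(-2)$-curve is the only effective divisor in its class. On the other hand, by Riemann-Roch, every $(-2)$-class whose period vector is a positive multiple of $v_i^j$ is effective. Hence $\alpha_i$ is irreducible on $X_j$. The associative ends $P_i$ correspond to the special Lagrangian ends $L_i^j=\Sigma_i^j\times\R^+\nu_i^j$, where $\nu_i^j\perp v_i^j$ and $\nu_i^j\to\nu_i$.

\subsection{Deforming the local models}\label{sec:deform}

We prove part 2 of Theorem \ref{thm:K3}, and (E) in part 1. Suppose $k=0$ or the $X_j$ are aligned, and fix a smooth $L=L(m)$.

Choose embeddings $\Psi_j$ of a tubular neighborhood of $L$, of fixed radius, into $X_j\times\R^2$, converging to the identity on compact sets. On the $i$-th end, we take $\Psi_j$ to be the product of a diffeomorphism near the identity sending $\Sigma_i$ to $\Sigma_i^j$, and the rotation sending $\nu_i$ to $\nu_i^j$. The pullbacks of $\omega^j$ and $\ImO^j$ converge uniformly to $\omega$ and $\ImO$, with all derivatives, and they vanish on the model ends.

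For small $\delta>0$, let $C^{l,1/2}_\delta$ denote the H\"older spaces on $L$ with decay $e^{-\delta t}$. A small 1-form $a\in C^{2,1/2}_\delta$ corresponds to a normal field, with graph $L_a$. Define
\[
\mathcal F_j(a)=\big(\Psi_j^*\omega^j|_{L_a},\ \Psi_j^*\ImO^j|_{L_a}\big).
\]

\textbf{Step 1 (The target).} Let $\mathcal Y\subset C^{1,1/2}_\delta$ be the closed subspace of pairs consisting of an exact 2-form and a 3-form with integral zero. We claim that $\mathcal F_j$ takes values in $\mathcal Y$.

The projection of $L$ to $X$ lies in $u^{-1}(\overline U)$. This set retracts onto the preimage of a tree joining the monopole points in $\overline U$, so its second homology is spanned by the corresponding $\alpha_{ab}$. By assumption, $[\omega_3^j]$ vanishes on these classes. Thus the first component is exact. Next, $\ImO^j=d(y_1\omega_1^j+y_2\omega_2^j)$, and this primitive vanishes on each $L_i^j$. By Stokes' theorem, the second component has integral zero.

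\textbf{Step 2 (The linearization).} On a fixed small ball, $\mathcal F_j$ converges in $C^1$ to the analogous map $\mathcal F$ for $X$. We have $\mathcal F(0)=0$, and up to signs $d\mathcal F_0(a)=(da,d{*a})$ \cite{M}. We use the standard fact \cite{LM} that for $f\in C^{0,1/2}_\delta$ with integral zero, the equation $\Delta h=f$ has a solution with $dh\in C^{1,1/2}_\delta$, unique up to a constant.

An exact 2-form in $C^{1,1/2}_\delta$ has a primitive in the same space: integrate along the ends, and use $H^1(S^2)=0$ for the compactly supported remainder. Adding a suitable $dh$ prescribes $d{*a}$, and Schauder estimates give $a\in C^{2,1/2}_\delta$. So $d\mathcal F_0$ maps onto $\mathcal Y$. In the same way, each class in $H^1(L;\R)=\R^k$ has a compactly supported representative, and hence a unique representative in $\ker d\mathcal F_0$.

\textbf{Step 3 (Conclusion).} By the implicit function theorem, for large $j$ the zeros of $\mathcal F_j$ in a fixed neighborhood of $0$ form a $k$-dimensional ball. They give distinct smooth embedded special Lagrangians $\Psi_j(L_a)$ with ends $L_i^j$, all diffeomorphic to $L$. When $k=0$, there is exactly one zero in this neighborhood. \qed

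\subsection{The convex potential of a cycle}

To control arbitrary solutions, we attach a convex function to each one. It is the Airy stress function of the projection to $\R^2$, and it plays the role of the Ronkin function of an amoeba \cite{PR}. For a different approach to large-scale limits, under an assumed mass bound, see \cite{Li}.

Let $T$ be a cycle whose support lies above a compact subset of the 4-manifold. The measures
\[
\mu_{rs}=\tfrac1{2\pi}\,y_*\big(\langle\nabla^Ty_r,\nabla^Ty_s\rangle\,\|T\|\big),\qquad r,s\in\{1,2\},
\]
form a positive semi-definite symmetric matrix on $\R^2$. The first variation along $\chi(y)\partial_{y_s}$ shows that it is divergence free. So there is a convex function $\psi$ on $\R^2$, unique up to an affine function, with
\[
\psi_{11}=\mu_{22},\qquad\psi_{12}=-\mu_{12},\qquad\psi_{22}=\mu_{11}.
\]
On Lagrangian planes, $|\nabla^Ty_1|^2+|\nabla^Ty_2|^2=1$. Therefore
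\begin{equation}\label{laplace}
2\pi\Delta\psi=y_*\|T\|.
\end{equation}
Let $\cA(T)\subset\R^2$ be the projection of the support of $T$. The function $\psi$ is locally affine off $\cA(T)$. Let $\cN(\psi)$ be the closure of the set of all subgradients of $\psi$, which is a convex set.

Now let $T_j$ be any cycles in $X_j\times\R^2$ with ends $L_i^j$, and let $\psi_j$ be their potentials.

\begin{lemma}[Localization]\label{lem:local}
We can normalize $\psi_j$ so that the sets $\cN(\psi_j)$ are triangles converging to $\overline U$. The mass of $T_j$ above any disc of radius $R$ is at most $CR$. For large $j$, the support of $T_j$ lies in $K\times\R^2$, where $K=\{|u|\le\rho\}\subset X$. The constants $C$ and $\rho$ depend only on $X$.
\end{lemma}

\begin{proof}
The function $\psi_j$ is affine on each of the three unbounded regions between the ends. So $\psi_j(\lambda y)/\lambda$ converges to a piecewise linear function as $\lambda\to\infty$, and this limit is the support function of $\cN(\psi_j)$. By \eqref{laplace}, its normal derivative jumps by $|v_i^j|/2\pi$ across $\R^+\nu_i^j$. Thus $\cN(\psi_j)$ is the triangle with outer normals $\nu_i^j$ and side lengths $|v_i^j|/2\pi$. This proves the first claim. In particular $|\nabla\psi_j|\le C$, and integrating \eqref{laplace} over a disc gives the second.

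Since $X$ is ALE, for large $\rho$ every point with $|u|=\rho$ is the center of a nearly Euclidean ball of radius $c\sqrt\rho$. For fixed $\rho$ and large $j$, the same is true in $X_j$. If the support of $T_j$ met $\{|u|=\rho\}$, the monotonicity formula would give $c'\rho^{3/2}\le C\rho^{1/2}$. Fix $\rho$ for which this fails. Then the part of $T_j$ outside $K\times\R^2$ is a compact cycle, so it vanishes.
\end{proof}

\subsection{Uniqueness when the triangle is empty}

Assume $k=0$. We call $(T,\psi)$ a \emph{limit} if it is a subsequential limit of $\big(T_j-z_j,\ \psi_j(\cdot+z_j)-\psi_j(z_j)\big)$, for some $z_j\in\R^2$. By Lemma \ref{lem:local}, every sequence $z_j$ yields a limit. It is a cycle in $K\times\R^2$ with potential $\psi$, it satisfies the hypotheses of Lemma \ref{lem:invariant}, and $\cN(\psi)\subset\overline U$. If $z_j$ stays at bounded distance from $\cA(T_j)$, then $T\ne0$. By a diagonal argument, a limit of translates of a limit is again a limit.

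\begin{lemma}\label{lem:cylinder}
Let $(T,\psi)$ be a limit such that $T\ne0$ and $\cN(\psi)$ has empty interior. Then $T$ is a translate of some $\Sigma_i\times\R\nu_i$ with multiplicity one, and $\cN(\psi)=[p_i,p_{i+1}]$.
\end{lemma}

\begin{proof}
\textbf{Step 1 (Splitting).} Let $\cN(\psi)$ lie on a line parallel to a unit vector $w$. The second derivative of $\psi$ along $w^\perp$ vanishes, which means $\nabla^T(w\cdot y)=0$. So the constant field $w^\perp$ is tangent to $T$, and $T=\Gamma\times\R w^\perp$. With a suitable orientation, the 2-current $\Gamma$ is calibrated by $w_1\omega_1+w_2\omega_2$. By \eqref{laplace}, its mass is $2\pi$ times the length of $\cN(\psi)$.

Closed integral currents calibrated by a K\"ahler form are holomorphic chains \cite{Ki}. Applying this in $X\times\R w\subset X\times\mathbb C$, we find that $\Gamma$ is a finite sum of compact curves in slices $X\times\{\text{point}\}$. Each is a sphere above a segment parallel to $w$ which joins two monopole points.

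We will show that these segments lie in $\overline U$. Suppose instead that one of them contains a point $q\notin\overline U$. We may assume that the corresponding cylinder lies above a line through $0\in\R^2$. Choose a unit vector $e\in\R^2$, not perpendicular to any horizontal segment between monopole points, such that $q_3\ne0$ or $e\cdot q\notin e\cdot\overline U$. Moving $q$ slightly, we may also assume $e\cdot q\ne e\cdot p_a$ for all $a$.

\textbf{Step 2 (A strip meets boundedly many pieces).} There are $R,c>0$ such that, for large $j$,
\[
\psi_j(z+Re)+\psi_j(z-Re)-2\psi_j(z)\ge c\qquad\text{whenever }\operatorname{dist}(z,\cA(T_j))\le1.
\]
Otherwise, some non-zero limit would have a potential that is affine along the line $\R e$. Its subgradients would lie on a line perpendicular to $e$, contrary to Step 1 and the choice of $e$.

Write $T=\lim(T_j-z_j)$ and $b=e^\perp\cdot(y-z_j)$. The slope of $\psi_j$ along the line $\{b=0\}$ is monotone and bounded. So $\cA(T_j)\cap\{|b|\le1\}$ is covered by a bounded number of discs of bounded radius. After passing to a subsequence, it splits into a fixed number of clusters of bounded diameter, whose mutual distances diverge. Translating along $e$, the clusters give limits $T^1=T,\,T^2,\dots,T^M$.

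\textbf{Step 3 (A closed test form).} Put $f(u)=f_1(e\cdot u)f_2(u_3)$. Here $f_1'\ge0$ is supported very near $e\cdot q$ and is positive there, and $f_2\ge0$ is supported very near $q_3$ and equals $1$ in a neighborhood of it. Then $f$ is constant on $\overline U$ and near each monopole point. So $d\theta\wedge df$ is a smooth 3-form on $\R^3$, equal to $d\beta_0$ for some 2-form $\beta_0$ on $\R^3$. The form $\beta=\theta\wedge df-u^*\beta_0$ is smooth and closed on $X$, and it vanishes on each $\Sigma_i$.

Let $\chi\ge0$ be supported in $(-1,1)$, with integral one. Since $b$ is proper on the support of $T_j$, the number $T_j(\beta\wedge\chi(b)\,db)$ does not change when $\chi$ is translated. Sending $\chi$ to infinity shows that it is a signed sum of the periods $\int_{\alpha_i}\beta$, which are zero. The limits $T^l$ are invariant, and $du_3$ vanishes on them. In particular, $\beta_0$ contributes nothing in the limit, and we obtain
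\[
\sum_{l=1}^M T^l\big(f_1'f_2\,\chi\;\theta\wedge\sigma_e\big)=0.
\]
Every term is non-negative, and the cylinder through $q$ makes the first one positive. This is a contradiction.

\textbf{Step 4 (Multiplicity).} Since $k=0$, all the segments in Step 1 must be the same edge $[p_i,p_{i+1}]$. The length of $\cN(\psi)$ is $|p_{i+1}-p_i|$ times the number of spheres. Every other segment in $\overline U$ parallel to this edge is shorter than it. So there is one sphere, and $\cN(\psi)$ is the edge.
\end{proof}

Let $F_q(\psi)$ be the set of minimum points of $\psi(y)-q\cdot y$. We use three elementary facts. First, $F_q(\psi)$ is non-empty and compact exactly when $q\in\Int\cN(\psi)$. Second, in that case, if convex functions $\psi_l$ converge to $\psi$, then the sets $F_q(\psi_l)$ are eventually non-empty and uniformly bounded. Third, $\partial F_q(\psi)\subset\cA(T)$, because $\psi$ is not affine near a boundary point of $F_q(\psi)$.

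\begin{lemma}\label{lem:full}
If $(T,\psi)$ is a limit and $\cN(\psi)$ has non-empty interior, then $\cN(\psi)=\overline U$.
\end{lemma}

\begin{proof}
Otherwise there is $q\in U\cap\partial\cN(\psi)$. We first find points $z_l\to\infty$ in $\cA(T)$, at which $\psi$ has subgradients $q_l\to q$. If $F_q(\psi)$ is non-empty, it is an unbounded proper convex subset of the plane, and we take $z_l$ on its boundary. If it is empty, we take $q_l\in\Int\cN(\psi)$ tending to $q$, and $z_l\in\partial F_{q_l}(\psi)$.

Translating by $-z_l$ gives a limit $(T',\psi')$ with $T'\ne0$ and $q\in\cN(\psi')\subset\cN(\psi)$. By Lemma \ref{lem:cylinder}, $\cN(\psi')$ has an interior point $q'$. Then the compact set $F_{q'}(\psi)$ stays at bounded distance from $z_l$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K3}, part 1]
We show that for large $j$, the cycle $T_j$ is the submanifold constructed in Section \ref{sec:deform}.

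\textbf{Step 1 (There is one vertex).} Fix $q\in U$, and choose $z_j\in F_q(\psi_j)$. Consider a limit based at points $z_j'\in\cA(T_j)$ with $|z_j'-z_j|\to\infty$. It cannot have $\cN(\psi)=\overline U$, since then $F_q(\psi_j)$ would stay at bounded distance from $z_j'$. By Lemmas \ref{lem:cylinder} and \ref{lem:full}, it is a multiplicity one cylinder.

Fix a small $\eta>0$. By Allard's theorem, there is $R$ with the following property for large $j$. If $z\in\cA(T_j)\setminus B_R(z_j)$, then the part of $T_j$ above $B_2(z)$ is a single graph, of $C^2$-norm at most $\eta$, over a translate of some $\Sigma_i\times\R\nu_i$.

\textbf{Step 2 (There are three tubes).} Outside $B_R(z_j)$, the cycle therefore consists of tubes, each running in a direction within $O(\eta)$ of a fixed line $\R\nu_i$. Followed either way, a tube reaches $B_R(z_j)$ or escapes along an end of $T_j$. It cannot escape both ways, since no two of the $\nu_i$ are opposite. If it reaches $B_R(z_j)$ both ways, it stays above $B_{3R}(z_j)$. So outside $B_{3R}(z_j)$ there are only the three ends, and each continues as a tube all the way to $B_R(z_j)$.

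\textbf{Step 3 (The tubes do not drift).} On the $i$-th tube, the function $h=(\nu_i^j)^\perp\cdot y$ is harmonic. It satisfies $|dh|\le C\eta$, and both $h$ and $dh$ tend to zero at infinity. Lemma \ref{lem:decay}(a), with $\tau=*dh$, and elliptic estimates give $|h|\le C\eta$. Thus all three lines $\R\nu_i^j$ pass within $R+1$ of $z_j$, so $z_j$ is bounded. Moreover, outside a fixed compact set, $T_j$ is a union of $C^1$-small graphs over the $L_i^j$. By Lemma \ref{lem:decay}(b), these decay exponentially, uniformly in $j$.

\textbf{Step 4 (Conclusion).} Every subsequential limit of $T_j$ is now a cycle with ends $L_i$. By Theorem \ref{thm:local}, it is the smooth model $L$, so the convergence is smooth on compact sets. With the uniform decay, and $\delta<\gamma$, this gives $T_j=\Psi_j(L_{a_j})$ with $a_j\to0$ in $C^{2,1/2}_\delta$. Hence $a_j$ is the unique small zero of $\mathcal F_j$.
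\end{proof}

\subsection{Non-existence of the three-holed sphere}

We use two results from Floer theory, with mod 2 Novikov coefficients. The first is \cite[Theorem 2.2.1]{BC}, in the tame setting indicated in Section 2.1 of that paper.

\begin{proposition}[Biran-Cornea \cite{BC}, Po\'zniak \cite{P}]\label{prop:floer}
Let $Y$ be a tame exact symplectic manifold with $c_1=0$, and let $\Lambda,\Lambda_1,\Lambda_2,\Lambda_3$ be Lagrangian spheres of dimension at least two.
\begin{enumerate}
\item[(a)] Suppose an embedded Lagrangian cobordism in $Y\times\R^2$ has ends $\Lambda_1,\Lambda_2,\Lambda_3$, and all discs with boundary on it have zero symplectic area and zero Maslov index. Then $CF(\Lambda,\Lambda_1)$ is quasi-isomorphic to the cone of a chain map between $CF(\Lambda,\Lambda_2)$ and $CF(\Lambda,\Lambda_3)$.
\item[(b)] If $\Lambda$ and $\Lambda_1$ meet cleanly in a single circle, then $HF(\Lambda,\Lambda_1)$ has rank two.
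\end{enumerate}
\end{proposition}

Our test spheres lie above arcs in the plane, as in Khovanov-Seidel \cite{KS}.

\begin{proof}[Proof of Theorem \ref{thm:K3}, part 3]
Suppose that, for arbitrarily large $j$, there is a special Lagrangian submanifold $T_j$ with ends $L_i^j$ and $b_1=0$. By Lemma \ref{lem:local}, it lies in $K\times\R^2$.

\textbf{Step 1 (An exact ambient space).} Let $p_a\in U$. Let $Y$ be the ALE space obtained from $X$ by adding a distant monopole point $p_*\in\{u_3=0\}$, chosen so that $[p_a,p_*]$ contains no other monopole point. The form $\omega_3^Y$ is exact, since all its periods vanish. Also $(Y,\omega_3^Y)$ is tame, being K\"ahler with bounded geometry, and $c_1(Y)=0$.

The segment $[p_a,p_*]$ crosses exactly one edge of $U$, say the first. The Lagrangian sphere $\Lambda\subset Y$ above it meets $\Sigma_1$ cleanly in a circle, and misses $\Sigma_2$ and $\Sigma_3$. So
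\begin{equation}\label{floer}
HF(\Lambda,\Sigma_1)\ne0,\qquad HF(\Lambda,\Sigma_2)=HF(\Lambda,\Sigma_3)=0.
\end{equation}

\textbf{Step 2 (Transplanting).} Identify the regions $K'=\{|u|\le\rho+1\}$ of $X$ and $Y$. As $p_*\to\infty$, the form $\omega_3^Y$ converges smoothly to $\omega_3$ on $K'$. Since $X_j$ is aligned and all monopole points are coplanar, $\omega_3^j$ is exact on $K'$. For distant $p_*$ and large $j$, Moser's argument therefore gives a symplectic embedding $(K,\omega_3^j)\to(Y,\omega_3^Y)$ which is $C^1$-close to the inclusion. It sends $\Sigma_i^j$ to a Lagrangian sphere $\Lambda_i$ which is $C^1$-close to $\Sigma_i$, and hence Hamiltonian isotopic to it. It sends $T_j$ to an embedded Lagrangian in $Y\times\R^2$.

\textbf{Step 3 (The cobordism).} In a Weinstein neighborhood, each end is the graph of $dh$ over $\Lambda_i\times\R^+\nu_i^j$, where $h$ decays exponentially. Cut off $h$ far along the ends, and then bend the three rays so that they become horizontal. The result is an embedded Lagrangian cobordism with ends $\Lambda_1,\Lambda_2,\Lambda_3$ and $b_1=0$. Since $\omega_3^Y$ is exact and $c_1(Y)=0$, all discs with boundary on it have zero area and zero Maslov index. Proposition \ref{prop:floer}(a) now contradicts \eqref{floer}.
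\end{proof}

This completes the proof of Theorem \ref{thm:K3}. Together with Proposition \ref{prop:foscolo}, it proves Theorem \ref{thm:counter}.

\section{Appendix: exponential decay}

We prove Lemma \ref{lem:decay} by the energy argument used in \cite[Section 4.2]{EL}.

\begin{proof}
(a) The integral of $\tau$ over $S^2\times\{t\}$ is independent of $t$ and tends to zero, so it vanishes. Put $g(t)=\int_{S^2\times\{t\}}|dh|^2$. Subtracting the mean of $h$ and using the Poincar\'e inequality, we get $|\int_{S^2\times\{t\}}h\tau|\le Cg(t)$. Stokes' theorem then gives $\int_s^{s'}g\le C(g(s)+g(s'))$. Letting $s'\to\infty$, the function $E(s)=\int_s^\infty g$ satisfies $E\le Cg=-CE'$. This proves (a).

(b) In a translation invariant Weinstein neighborhood, the submanifold is the graph of a closed 1-form, which is $dh$ because $H^1(S^2)=0$. The form $\ImO$ restricts to zero on the zero section, so the radial homotopy gives a translation invariant primitive $\kappa$ which vanishes there. The pullback $\tau=(dh)^*\kappa$ is closed. By McLean's linearization \cite{M},
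\[
\pm\tau=*dh+O\big(|dh|\,(|dh|+|\nabla dh|)\big).
\]
So (a) applies to $\pm\tau$ when the graph is small in $C^1$. Interior estimates for the minimal surface system turn the $L^2$ decay into pointwise decay of all derivatives. The constants depend only on the geometry near the cylinder, which gives the uniformity.
\end{proof}

\end{document}
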